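\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[body={17cm,21cm}]{geometry}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathfrak p}

\begin{document}

\title[An ergodic theorem for quaternary quadratic forms]
{A pointwise ergodic theorem for definite quaternary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

In \cite{Ma02}, A.~Magyar studied the almost everywhere convergence of the averages
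\begin{equation}\label{av}
A_\lambda f(x)=\frac1{r(\lambda)}\sum_{z\in\Z^n,\ Q(z)=\lambda}f(T^zx),
\end{equation}
where $T$ is a measure preserving action of $\Z^n$ on a probability space, $Q$ is a positive definite integral form and $r(\lambda)$ is the number of solutions of $Q(z)=\lambda$. For a quadratic form in $n\geq5$ variables and a totally ergodic action, he showed that $A_\lambda f$ tends almost everywhere to the integral of $f$ when $f\in L^2$. His proof builds on the theorem of Magyar, Stein and Wainger \cite{MSW} that the discrete spherical maximal function is bounded on $\ell^p(\Z^n)$ for $n\ge5$ and $p>n/(n-2)$.

In four variables one has to exclude the integers $\lambda$ which are highly divisible by an anisotropic prime. For the sum of four squares and $4\nmid\lambda$, Hughes conjectured in \cite{Hu12} and \cite{Hu19} that the maximal function is bounded on $\ell^p(\Z^4)$ for $p>2$; see also \cite{HNW}. He proved $\ell^p$ bounds for certain very sparse sequences of radii in \cite{Hu19}, and bounds from $\ell^p$ to $\ell^q$ with $q>\max(p,2)$ in \cite{Hu20}. For a single radius there is an asymptotic formula of Magyar \cite{Ma07}, and there are sharp estimates of Han and Yang \cite{HY}.

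A maximal inequality does not by itself give the convergence of (\ref{av}). The solution sets of $Q(z)=\lambda$ are nearly disjoint from their translates, so there is no evident dense class of functions for which the averages converge. What is needed is an approximation of $A_\lambda$ whose error decays, uniformly for $\lambda$ of size $N^2$. The circle method bounds the maximal error in $\ell^2$ by $N^{2-n/2}$ when $n\geq 5$. For $n=4$ no such decay in $\ell^2$ is possible, as one sees by testing on a point mass.

We prove here that Magyar's theorem holds for \emph{every positive definite integral quadratic form in four variables} and every $f\in L^p$ with $p>2$. Namely, if the action is totally ergodic, then
$$
A_\lambda f\longrightarrow\int f\qquad\text{almost everywhere}
$$
as $\lambda\to\infty$ through the values of $Q$ which have bounded divisibility at the anisotropic primes. For an arbitrary action, the averages converge when $\lambda$ also converges in $\widehat\Z$ (Theorem \ref{main}). On the way we obtain the maximal inequality on $\ell^p(\Z^4)$, $p>2$, for all these forms (Theorem \ref{max}), which contains the inequality conjectured by Hughes. As an application, we get a four-dimensional version of the pinned distance theorem of Lyall and Magyar \cite{LM}.

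The new ingredient is a power saving for the maximal error when $f$ is bounded. We use Jutila's circle method \cite{Ju} with factorable moduli, a device introduced by Munshi \cite{Mu} for shifted convolution sums. Our moduli contain two small auxiliary primes $\ell$ and $m$. Let $\lambda(x)$ be the value at which the maximum is attained at the point $x$. If $\lambda(x)$ modulo $m$ is far from being a function of $x$ modulo $m$, a saving comes from the prime $\ell$, by way of the Loomis--Whitney inequality. In the opposite case it comes from the prime $m$, and only here is the boundedness of $f$ used.

We fix the following notation. After multiplying $Q$ by $2$ if necessary, we write $Q(z)=\langle z,z\rangle$, where $\langle x,y\rangle=x\cdot Sy$ and $S$ is a positive definite symmetric $4\times4$ integer matrix of determinant $d$. The norm $|\cdot|$ on $\R^4$ is the maximum norm, and $\|\xi\|$ is the distance from $\xi$ to the nearest integral point. The order of $\gamma\in\Q^4$ is its order in $\Q^4/\Z^4$. We put $e(t)=e^{2\pi it}$ and $e_q(t)=e(t/q)$. A star restricts a sum to invertible residues, $\bar a$ is the inverse of the residue $a$, and $c_q(n)=\sum^*_{a\bmod q}e_q(an)$ is the Ramanujan sum. For a function on $\Z^4$ we write $\widehat f(\xi)=\sum_yf(y)e(-y\cdot\xi)$, and $A_\lambda f$ refers to the action by translations. Implied constants, and the small positive constant $c$, may depend on $Q$, on the integer $e_0$ below, and on $p$ and $\epsilon$ where these occur.

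\begin{definition}
Fix an integer $e_0\ge0$. We denote by $\Lambda$ the set of positive integers $\lambda$ such that $r(\lambda)>0$ and $\operatorname{ord}_\p(\lambda)\le e_0$ for every prime $\p$ at which $Q$ is anisotropic.

An action of $\Z^4$ is called totally ergodic if its restriction to $q\Z^4$ is ergodic for every $q\geq1$.
\end{definition}

In \S\ref{s2} we construct the approximation to $A_\lambda$ by classical methods. The bilinear estimate which gives the power saving is proved in \S\ref{s3}. It is applied in \S\ref{s4} to the error term, and the theorems are deduced there.

\section{The main term}\label{s2}

The material of this section follows \cite{MSW} and \cite{Ma07}. Some care is required because the singular series of a quaternary form is not bounded above and below, so that we have to keep the exact normalization by $r(\lambda)$.

Here and in \S\ref{s4}, the number $N$ is a power of $2$, and
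$$
R=N^{1/10^7},\qquad\Lambda(N)=\Lambda\cap[N^2,4N^2).
$$
We let $N_0$ be a sufficiently large power of $2$. Let $U_t$ be the convolution on $\Z^4$ with the function $e^{-\pi Q(z)/N^2}e(tQ(z))$, and let $\Theta(t,\xi)$ be its Fourier multiplier. Then
\begin{equation}\label{circle}
r(\lambda)A_\lambda=e^{\pi\lambda/N^2}\int_0^1e(-\lambda t)\,U_t\,dt .
\end{equation}
For $(a,s)=1$, Poisson summation gives
\begin{equation}\label{poisson}
\Theta(a/s+\beta,\xi)=\sum_{\zeta\in s^{-1}\Z^4}G(a,s;\zeta)\,\Gamma_\beta(\xi-\zeta),
\end{equation}
where
$$
G(a,s;\zeta)=s^{-4}\sum_{z\bmod s}e\Big(\frac{aQ(z)}s-z\cdot\zeta\Big),\qquad
\Gamma_\beta(\theta)=\int_{\R^4}e^{-\pi Q(z)/N^2}e(\beta Q(z)-z\cdot\theta)\,dz .
$$
With $\mathfrak b=1+N^2|\beta|$, the usual evaluations of Gauss sums and Gaussian integrals show that
\begin{equation}\label{gauss}
G(a,s;\zeta)\ll s^{-2},\qquad\Gamma_\beta(\theta)\ll N^4\mathfrak b^{-2}\exp(-cN^2|\theta|^2/\mathfrak b^2).
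\end{equation}
If $s\le N$ and $|\beta|\le1/(sN)$, then $\rho=s\mathfrak b/N$ is at most $2$, and hence
\begin{equation}\label{gsum}
\sum_{\zeta\in s^{-1}\Z^4}|\Gamma_\beta(\xi-\zeta)|\ll N^4\mathfrak b^{-2}\exp(-c\|s\xi\|^2/\rho^2).
\end{equation}

Define a constant $c_Q>0$ and a probability measure $\sigma$ on the ellipsoid $Q=1$ by
$$
\int_{\R^4}F(z)\,dz=c_Q\int_0^\infty u\int F(\sqrt u\,z)\,d\sigma(z)\,du .
$$
For $\gamma\in\Q^4$ of order $q$ and $q\mid s$, put
$$
K_\lambda(s;\gamma)=\sideset{}{^*}\sum_{a\bmod s}e_s(-a\lambda)G(a,s;\gamma),\qquad
\mathfrak S_\lambda(\gamma)=\sum_{s\geq 1,\ q\mid s}K_\lambda(s;\gamma).
$$
The next lemma is an instance of Kloosterman's method. For sums of squares, compare Lemma 1 of \cite{Ma07}.

\begin{lem}\label{kloos}
The series $\mathfrak S_\lambda(\gamma)$ converges absolutely. If $N\geq N_0$, $\lambda\in\Lambda(N)$, the order of $\gamma$ is at most $R$ and $|\theta|\le2R/N$, then
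$$
\sum_{Q(z)=\lambda}e(-z\cdot(\gamma+\theta))=c_Q\lambda\,\mathfrak S_\lambda(\gamma)\,\widehat\sigma(\sqrt\lambda\,\theta)+O(N^{2-1/10}).
$$
\end{lem}

\begin{proof}
Write $s=s_0s_1$, where $s_0\mid(2d)^\infty$ and $(s_1,2d)=1$. As a function of $a$, the sum $G(a,s;\zeta)$ is the product of a function of $a$ modulo $s_0$ which is $O(s_0^{-2})$ and of $s_1^{-2}e_{s_1}(n\bar a)$, for some integer $n$. Completion of sums and Weil's bound give, for every interval $I$ of residues modulo $s$,
$$
\sideset{}{^*}\sum_{\bar a\in I}e_s(-a\lambda)G(a,s;\zeta)\ll s^\epsilon s_0^{-1}s_1^{-3/2}(s_1,\lambda)^{1/2}.
$$
The right side, multiplied by $s^{1/4}$ and summed over all $s$, is $O(\lambda^\epsilon)$. This proves the absolute convergence, and shows that the sum of the right side over $s>\sqrt N$ is $O(N^{-1/8+\epsilon})$.

Apply the Farey dissection of order $N$ to (\ref{circle}), and insert (\ref{poisson}) with $\xi=\gamma+\theta$. For fixed $s$ and $\beta$, the point $a/s+\beta$ lies on the arc of $a/s$ if and only if $\bar a$ lies in a certain interval modulo $s$. This interval is empty for $|\beta|>1/(sN)$ and complete for $|\beta|<1/(2sN)$; see \cite[Chapter 20]{IK}. By (\ref{gsum}), the moduli $s>\sqrt N$ contribute $O(N^{2-1/8+\epsilon})$.

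For $s\le\sqrt N$, the range $|\beta|>N^{-7/4}$ contributes $O(N^{7/4}\log N)$ by (\ref{gauss}) and (\ref{gsum}). In the remaining range the sum over $a$ is complete. There the terms with $\zeta\ne\gamma$ are negligible by (\ref{gauss}), since $\mathfrak b\le2N^{1/4}$ and $|\xi-\zeta|\ge1/(2R\sqrt N)$. In the terms with $\zeta=\gamma$ we extend the integral to all real $\beta$ and then the sum to all $s$, with errors of the same sizes as before. Finally
$$
\int_\R e(-\beta\lambda)\Gamma_\beta(\theta)\,d\beta=e^{-\pi\lambda/N^2}c_Q\lambda\,\widehat\sigma(\sqrt\lambda\,\theta)
$$
by Fourier inversion.
\end{proof}

For a prime $\p$, the local density of $Q$ at $\lambda$ is
$$
\mathfrak S_{\lambda,\p}=\sum_{i\ge0}K_\lambda(\p^i;0)=\lim_{i\to\infty}\p^{-3i}\,\#\{z\bmod\p^i:\ Q(z)\equiv\lambda\bmod \p^i\}.
$$

\begin{lem}\label{sing}
For $\lambda\in\Lambda$ one has $\mathfrak S_\lambda(0)\gg\lambda^{-\epsilon}$ and $r(\lambda)\gg\lambda^{1-\epsilon}$. If $\gamma$ has order $q$, then
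\begin{equation}\label{ratio}
\mathfrak s_\lambda(\gamma):=\frac{\mathfrak S_\lambda(\gamma)}{\mathfrak S_\lambda(0)}
=\prod_{\p\mid q}\mathfrak S_{\lambda,\p}^{-1}\sum_{q\mid s\mid q^\infty}K_\lambda(s;\gamma),
\qquad\text{and}\qquad\prod_{\p\mid q}\mathfrak S_{\lambda,\p}^{-1}\ll\frac q{\varphi(q)} .
\end{equation}
\end{lem}

\begin{proof}
The number $K_\lambda(s;\gamma)$ is the mean value of $c_s(Q(z)-\lambda)e(-z\cdot\gamma)$. Hence $K_\lambda(ss';\gamma)=K_\lambda(s;\gamma)K_\lambda(s';0)$ when $q\mid s$ and $(s,s')=1$, and the series factor accordingly.

If $\p\nmid2d$, then $K_\lambda(\p^i;0)=\pm\p^{-2i}c_{\p^i}(\lambda)$. So $\mathfrak S_{\lambda,\p}\ge1-\p^{-1}$, and $\mathfrak S_{\lambda,\p}\ge1-\p^{-2}$ if also $\p\nmid\lambda$. If $\p\mid2d$, then $Q(z)=\lambda$ has a solution in $\Z_\p^4$ whose divisibility by $\p$ is bounded independently of $\lambda$. This is clear when $\operatorname{ord}_\p(\lambda)$ is bounded. When $\operatorname{ord}_\p(\lambda)$ is large, $Q$ is isotropic at $\p$, and Hensel's lemma gives a solution close to a primitive isotropic vector. Another application of Hensel's lemma gives $\mathfrak S_{\lambda,\p}\gg1$. This proves (\ref{ratio}) and the bound for $\mathfrak S_\lambda(0)$. The bound for $r(\lambda)$ follows from Lemma \ref{kloos}.
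\end{proof}

Since $\sum_{q\mid s\mid q^\infty}\varphi(s)s^{-2}=1/q$, we have in particular $\mathfrak s_\lambda(\gamma)\ll1$. Fix a smooth function $\chi:\R^4\to[0,1]$ which equals $1$ for $|\theta|\le1$ and vanishes for $|\theta|\ge2$.

\begin{definition}
Let $N\ge N_0$ and $\lambda\in\Lambda(N)$. For $q\le R$, let $M_{\lambda,q}$ be the convolution operator on $\Z^4$ with multiplier
$$
\sum_{\gamma\in\Q^4\text{ of order }q}\mathfrak s_\lambda(\gamma)\,\mathfrak m_\lambda(\xi-\gamma),\qquad\text{where}\quad
\mathfrak m_\lambda(\theta)=\chi(N\theta/R)\,\widehat\sigma(\sqrt\lambda\,\theta).
$$
Put $M_{\lambda,q}=0$ if $q>R$ or $N<N_0$, and $M_\lambda=\sum_qM_{\lambda,q}$. Let $\Pi_N$ be the operator with multiplier $\sum_\gamma\chi(N(\xi-\gamma)/R)$, where $\gamma$ runs over the points of order at most $R$.
\end{definition}

There are $O(R^5)$ such points modulo $\Z^4$, and the corresponding terms have disjoint supports. So the multiplier of $\Pi_N$ takes values in $[0,1]$, and its kernel has $\ell^1$ norm $O(R^5)$.

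\begin{lem}\label{low}
For $N\geq N_0$ and $\lambda\in\Lambda(N)$, the kernel of $A_\lambda\Pi_N-M_\lambda$ has $\ell^1$ norm $O(R^{-2})$.
\end{lem}

\begin{proof}
By Lemmas \ref{kloos} and \ref{sing} the multiplier is $O(N^{-1/11})$. It is supported on a subset of $\T^4$ of measure $O(R^9N^{-4})$. By Plancherel's theorem and Cauchy's inequality, the kernel has $\ell^1$ norm $O(R^{9/2}N^{-1/11})$ on any cube of side $O(N)$. Outside a suitable such cube, the kernels of both $A_\lambda\Pi_N$ and $M_\lambda$ have $\ell^1$ norm $O(R^{-2})$, by the rapid decay of $\widehat\chi$.
\end{proof}

\begin{prop}\label{mainterm}
For $Y\ge1$ and $f\in\ell^2(\Z^4)$,
$$
\Big\|\sum_{Y\le q<2Y}\ \sup_{\lambda\in\Lambda}|M_{\lambda,q}f|\Big\|_2\ll Y^{-1/2}\|f\|_2 .
$$
\end{prop}

\begin{proof}
The maximal operator formed from the multipliers $\mathfrak m_\lambda$ is bounded on $L^2(\R^4)$, by Stein's spherical maximal theorem \cite{St} and the Hardy--Littlewood maximal theorem. We only need those $\lambda$ for which $N\ge N_0$ and $R\ge q$, and for these $\mathfrak m_\lambda$ is supported in $|\theta|\le(10q)^{-2}$. Let $V_{\lambda,q}$ be the operator on $\Z^4$ with multiplier $\sum_{\gamma\in q^{-1}\Z^4}\mathfrak m_\lambda(\xi-\gamma)$. The sampling principle \cite[Corollary 2.1]{MSW} states that such a periodization of multipliers supported in $|\theta|<1/(2q)$ increases the norm of the maximal operator by at most an absolute constant. Thus $\|\sup_\lambda|V_{\lambda,q}f|\|_2\ll\|f\|_2$, uniformly in $q$.

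Let $\widehat{f_q}$ be the restriction of $\widehat f$ to the cubes $|\xi-\gamma|\le(10q)^{-2}$ with $\gamma$ of order $q$. Define $f_{q,s,a}$ by multiplying $\widehat{f_q}$ by $G(a,s;\gamma)$ on the cube around $\gamma$. By (\ref{ratio}),
$$
M_{\lambda,q}f=\prod_{\p\mid q}\mathfrak S_{\lambda,\p}^{-1}\sum_{q\mid s\mid q^\infty}\ \sideset{}{^*}\sum_{a\bmod s}e_s(-a\lambda)\,V_{\lambda,q}f_{q,s,a} .
$$
As $\|f_{q,s,a}\|_2\ll s^{-2}\|f_q\|_2$, we get $\|\sup_\lambda|M_{\lambda,q}f|\|_2\ll\|f_q\|_2/\varphi(q)$. The cubes belonging to $Y\le q<2Y$ are disjoint, and $\sum_{q\geq Y}\varphi(q)^{-2}\ll1/Y$. Cauchy's inequality finishes the proof.
\end{proof}

\section{Bilinear forms with two auxiliary primes}\label{s3}

This section is independent of the previous one. Let $L$ be large, and let
$$
M=L^{4000},\qquad M^{20}\le K\le M^{100},\qquad D=LMK .
$$
The letters $\ell$, $m$ and $k$ denote primes in $(L,2L]$, $(M,2M]$ and $(K,2K]$ respectively, and $\E$ denotes the average over the indicated primes. We use the moduli $q=\ell mk$, which lie in $(D,8D]$, and the weight
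\begin{equation}\label{weight}
w(n)=\frac1Z\sum_qc_q(n),\qquad Z=\sum_q\varphi(q).
\end{equation}

Let $\mathcal C$ be the set of lattice points in a cube of side $D/2$ with edges parallel to the axes. We fix a function $f$ supported on $\mathcal C$, a set $X\subseteq\mathcal C$, complex numbers $g(x)$ with $|g(x)|\le1$, and arbitrary integers $\lambda(x)\in[1,D^2]$ for $x\in X$. For $X'\subseteq X$ put
$$
B_q(X')=\sum_{x\in X'}g(x)\sum_yf(y)\,c_q\big(Q(x-y)-\lambda(x)\big).
$$
The points of $\mathcal C$ are distinct modulo $q$. So the first part of the following lemma gives
\begin{equation}\label{trivial}
|B_q(X')|\le q^3\|f\|_2|X'|^{1/2},
\end{equation}
and our aim is to improve on this on average over $q$.

\begin{lem}\label{finite}
Let $(n,2d)=1$, let $H\subseteq(\Z/n)^4$, and let $\nu:H\to\Z/n$ be any function. Consider the matrix with entries $c_n(Q(x-y)-\nu(x))$, where $x\in H$ and $y\in(\Z/n)^4$.

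i) Its operator norm is at most $n^3$.

ii) If $n$ is prime and $\langle v,x\rangle$ is constant on $H$ for some $v\in\F_n^4$ with $Q(v)\ne0$, then its operator norm is at most $(2n^5)^{1/2}$.
\end{lem}

\begin{proof}
For $(a,n)=1$, convolution with $e_n(aQ)$ multiplies the character $e_n(\langle b,x\rangle)$ by the number $\big(\frac dn\big)n^2e_n(-\overline{4a}\,Q(b))$. Summing over $a$ gives i).

For ii), let $H'$ be the affine hyperplane orthogonal to $v$ which contains $H$, and apply the matrix to $\Phi=\sum_b\phi_be_n(\langle b,\cdot\rangle)$. By Cauchy's inequality in $a$, the square of the norm of the result is at most
$$
n^5\sum_{s\in\F_n}\sum_{x\in H'}\Big|\sum_b\phi_b\,e_n\big(\langle b,x\rangle+sQ(b)\big)\Big|^2 .
$$
On expanding the square, only the pairs $b_1,b_2$ with $b_1-b_2\in\F_nv$ and $Q(b_1)=Q(b_2)$ remain. For each $b_1$ there are at most two such $b_2$. The expression is therefore at most $2n^9\sum|\phi_b|^2=2n^5\|\Phi\|_2^2$.
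\end{proof}

\begin{definition}
For a positive integer $u$, a $u$-class is a non-empty subset of $X$ of the form
$$
\{x\in X:\ x\equiv r\ \text{ and }\ \lambda(x)\equiv\nu\bmod u\}.
$$
Put $\delta=L^{-92}$. An $m$-class is called small if it has at most $\delta(D/m)^4$ elements, and large otherwise.
\end{definition}

On the small classes, the saving comes from the prime $\ell$.

\begin{lem}\label{small}
Fix $m$, and let $X'$ be a union of small $m$-classes. Then
$$
\E_{\ell,k}|B_q(X')|^2\ll D^6L^{-1}\|f\|_2^2\,|X| .
$$
\end{lem}

\begin{proof}
Put $u=mk$, so that $c_q=c_uc_\ell$, and let $\kappa_x(y)=c_\ell(Q(x-y)-\lambda(x))$. By Cauchy's inequality in $y$ and in $a$,
$$
|B_q(X')|^2\le\|f\|_2^2\;u\sideset{}{^*}\sum_{a\bmod u}\ \sum_{y\bmod q}\Big|\sum_{x\in X'}g(x)\,e_u\big(aQ(x-y)-a\lambda(x)\big)\kappa_x(y)\Big|^2 .
$$
After the summation over $y$ modulo $u$, only pairs of points which are congruent modulo $u$ remain. So the sum over $y$ equals
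$$
u^4\sum_{r\bmod u}\ \sum_{y\bmod\ell}\Big|\sum_{x\in X',\ x\equiv r}g(x)\,e_u(-a\lambda(x))\kappa_x(y)\Big|^2 .
$$
We now sum this over all residues $a$, and obtain
\begin{equation}\label{classes}
|B_q(X')|^2\le u^6\|f\|_2^2\sum_H\ \sum_{y\bmod\ell}\Big|\sum_{x\in H}g(x)\kappa_x(y)\Big|^2,
\end{equation}
where $H$ runs over the $u$-classes contained in $X'$. These classes do not depend on $\ell$. Two points of one class differ by $uh$ with $|h|\le L/2$. Thus a class has at most $L^4$ points, and they are distinct modulo $\ell$.

Call $H$ flat if it lies in an affine hyperplane of $\R^4$. In that case Cramer's rule provides a non-zero integral vector $v$ with $|v|\ll L^3$ such that $\langle v,x\rangle$ is constant on $H$. As $0<Q(v)\ll L^6$, at most six of the primes $\ell$ divide $Q(v)$. By Lemma \ref{finite}, the term of (\ref{classes}) belonging to $H$ is at most $\ell^6|H|$ for these primes and at most $2\ell^5|H|$ for all the others. Its average over $\ell$ is therefore
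$$
\ll L^5(\log L)\,|H| .
$$
To avoid the factor $\log L$, we shall show that the exceptional primes also give a saving. If $\ell\mid Q(v)$ with $v$ primitive, then $|v|\gg L^{1/2}$. The lattice orthogonal to $v$ then has covolume $\gg L^{1/2}$, so that $|H|\ll L^{5/2}$. For distinct $x,x'\in H$, the evaluation of the Gauss sums gives
$$
\sum_{y\bmod \ell}\kappa_x(y)\kappa_{x'}(y)=\pm\ell^2\sum_{t\neq0,1}c_\ell\big(t(1-t)Q(x-x')-t\lambda(x)-(1-t)\lambda(x')\big).
$$
This is $O(\ell^3)$ unless $\ell\mid Q(x-x')$, and it is $O(\ell^4)$ in any case. For a given $x$, the vectors $h=(x-x')/u$ with $\ell\mid Q(h)$ lie on $O(L)$ ellipsoids in the hyperplane orthogonal to $v$. By Minkowski's theorem, the lattice orthogonal to $v$ carries a non-zero integral linear form of norm $O(L^{-1/6})$. Hence these vectors lie on $O(L^{11/6})$ plane ellipses. Each ellipse is defined by equations with coefficients $L^{O(1)}$, so it contains $O(L^\epsilon)$ lattice points by the divisor bound. Schur's test now bounds the term belonging to $H$ by $O(L^{35/6+\epsilon}|H|)$. It follows that the average over $\ell$ of this term is $O(L^5|H|)$ for every flat class.

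For the other classes we use the bound $\ell^6|H|$. It remains to show that the number of points in non-flat classes is $O(|X|/L)$ on average over $k$. Such a class contains five points $x+mkh_i$, where $h_0=0$ and $h_1,\dots,h_4$ are linearly independent. There are $O(L^{16})$ choices of these vectors. Fix one choice and a small $m$-class $A$, and let
$$
\Sigma=\{(x,j)\in\Z^4\times\Z:\ x+mjh_i\in A\ \text{ for }0\le i\le4\}.
$$
The kernels of the five maps $(x,j)\mapsto x+mjh_i$ are spanned by the vectors $(-mh_i,1)$, which form a basis of $\R^5$. The Loomis--Whitney inequality \cite{LW} bounds $|\Sigma|^4$ by the product of the cardinalities of the five images. Hence
$$
|\Sigma|\le|A|^{5/4}\le\delta^{1/4}LK\,|A| .
$$
Every $u$-class lies in a single $m$-class. So the number of points in non-flat classes, summed over $k$, is $O(L^{21}\delta^{1/4}K|X|)=O(L^{-2}K|X|)$. This is enough, since there are $\gg K/\log K$ primes $k$ and $\log K\ll\log L$.
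\end{proof}

For the large classes we must first remove the frequencies of $f$ which interact with $m$. Put $\tau=M^{-11}$. For $\xi\in\T^4$ let
\begin{align*}
\mathcal Z(\xi)&=\{v\in\Z^4:\ |v|\le2M,\ \operatorname{dist}(v\cdot\xi,\Z)\le\tau\},\\
\mathcal Z_m(\xi)&=\{v\in\Z^4:\ |v|\le2M,\ \operatorname{dist}(v\cdot\xi,m^{-1}\Z)\le\tau\}.
\end{align*}
Let $V(\xi)$ be the lattice of integral points in the linear span of $\mathcal Z(\xi)$. The determinant $\det V$ of a lattice is its Gram determinant with respect to $\langle\,,\rangle$, and the zero lattice has determinant $1$.

\begin{definition}
A frequency $\xi$ is called good for $m$ if $\mathcal Z_m(\xi)=\mathcal Z(\xi)$ and $m\nmid\det V(\xi)$. We let $f_m\in\ell^2(\Z^4)$ be the function whose Fourier transform is the restriction of $\widehat f$ to the frequencies which are not good for $m$.
\end{definition}

\begin{lem}\label{good}
Every $\xi$ is good for all but $O(1)$ primes $m$. In particular $\sum_m\|f_m\|_2^2\ll\|f\|_2^2$.
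\end{lem}

\begin{proof}
As $1\le\det V(\xi)\ll M^8$, only $O(1)$ primes $m$ divide this determinant. Suppose that $\mathcal Z_m(\xi)\ne\mathcal Z(\xi)$ for nine primes $m_1,\dots,m_9$. Then there are vectors $v_i$ with $|v_i|\le2M$ and integers $b_i$ prime to $m_i$ such that $\|v_i\cdot\xi-b_i/m_i\|\le\tau$. The sums $\sum a_iv_i$ with integers $0\le a_i<M$ take only $O(M^8)$ values. So there is a non-trivial relation $\sum a_iv_i=0$ with $|a_i|<M$. It gives
$$
\Big\|\sum a_ib_i/m_i\Big\|\le9M\tau<(2M)^{-9}.
$$
The sum is thus an integer, and $m_i\mid a_i$ for all $i$. This is a contradiction.
\end{proof}

On the large classes, the saving comes from the prime $m$.

\begin{lem}\label{large}
Fix $m$. Let $X'\subseteq X$, let $\mathcal R$ be its image in $\F_m^4$, and suppose that there is a function $\nu:\mathcal R\to\F_m^\times$ with $\lambda(x)\equiv\nu(x\bmod m)$ on $X'$. Then
$$
\E_{\ell,k}|B_q(X')|^2\ll D^6(\log D)^2|X'|\Big(M^{-1/20}\|f\|_2^2+\|f_m\|_2^2+M^{-1/5}|\mathcal R|(D/m)^4\|f\|_\infty^2\Big).
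$$
\end{lem}

\begin{proof}
Step 1. For $r\in\mathcal R$ put $\kappa_r(y)=c_m(Q(y-r)-\nu(r))$, and write $n=\ell k$. The points of $X'$ which are congruent to $r$ modulo $m$ are distinct modulo $n$. Lemma \ref{finite} i) for the modulus $n$ and Cauchy's inequality in $r$ give
$$
|B_q(X')|^2\le n^6|X'|\sum_{r\in\mathcal R}\ \sum_{s\bmod n}\Big|\sum_{y\equiv s\bmod n}(f\kappa_r)(y)\Big|^2 .
$$
In each coordinate, a residue class modulo $n$ meets the cube in fewer than $m/2+1$ consecutive terms. Hence the sum over $s$ is at most
$$
16\,m^{-4}\sum_{s\in\Z^4}\Big|\sum_{h\in\{1,\dots,m\}^4}(f\kappa_r)(s+nh)\Big|^2 .
$$
Fix a smooth function $\psi\ge0$ which is supported in $[1/2,5]$ and equals $1$ on $[1,4]$. Let $(\psi_n)$ be the probability distribution on the integers prime to $m$ which is proportional to $\psi(n/LK)$, and put $\Psi(\theta)=\sum\psi_ne(n\theta)$. Define
$$
\Omega(\xi)=m^{-4}\sum_n\psi_n\Big|\sum_{h\in\{1,\dots,m\}^4}e(nh\cdot\xi)\Big|^2=\sum_{v\in\Z^4}\omega_v\Psi(v\cdot\xi).
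$$
Here $0\le\omega_v\le1$, $\omega_0=1$, and $\omega_v=0$ for $|v|\ge m$. By positivity and Plancherel's theorem,
\begin{equation}\label{energy}
\E_{\ell,k}|B_q(X')|^2\ll(LK)^6(\log D)^2|X'|\,\mathcal E(f),\qquad
\mathcal E(F)=\sum_{r\in\mathcal R}\int_{\T^4}|\widehat{F\kappa_r}(\xi)|^2\,\Omega(\xi)\,d\xi .
\end{equation}

\medskip
Step 2. For $b\in\F_m^4$ write $\xi_b=\xi+Sb/m$. Since $m\nmid n$, every subspace $U$ of $\F_m^4$ satisfies
\begin{equation}\label{mass}
m^{-4}\sum_{b\in U^\perp}\Omega(\xi_b)=|U|^{-1}\sum_{v\bmod m\,\in\,U}\omega_v\Psi(v\cdot\xi).
\end{equation}
In particular $\sum_b\Omega(\xi_b)=m^4$. For $F\in\ell^2(\Z^4)$ and $y\in\F_m^4$, let $\Phi_\xi(y)$ be the Fourier transform at $\xi$ of the restriction of $F$ to the residue class $y$. Then $\mathcal E(F)=\int J(\xi)\,d\xi$, where
$$
J(\xi)=m^{-4}\sum_b\Omega(\xi_b)\sum_{r\in\mathcal R}\Big|\sum_{y\in\F_m^4}\Phi_\xi(y)\kappa_r(y)e_m(-\langle b,y\rangle)\Big|^2 .
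$$
Lemma \ref{finite} i) gives $J(\xi)\le m^6\|\Phi_\xi\|_2^2$, and so $\mathcal E(F)\le m^6\|F\|_2^2$. We use this bound for $f_m$.

From now on $F=f-f_m$. The functions $J(\xi)$ and $|\Phi_\xi(y)|$ do not change when $\xi$ is replaced by $\xi_b$, and they vanish if none of the $\xi_b$ is good. To estimate $J(\xi)$ we may thus assume that $\xi$ is good. Let $V=V(\xi)$ have rank $j$. Its reduction $\bar V$ is a non-degenerate subspace of $\F_m^4$ of dimension $j$. We write $y=y'+y''$ for the decomposition of a vector along $\bar V\oplus\bar V^\perp$.

If $\xi_b$ is good as well, then $\mathcal Z(\xi_b)=\mathcal Z_m(\xi)=\mathcal Z(\xi)$. This gives $\|\langle v,b\rangle/m\|\le2\tau$ for $v\in\mathcal Z(\xi)$, and hence $m\mid\langle v,b\rangle$. The lattice generated by $\mathcal Z(\xi)$ has index $O(M^4)$ in $V$. We add to the definition of a good frequency the requirement that $m$ does not divide this index; Lemma \ref{good} remains true. Then $\mathcal Z(\xi)$ spans $\bar V$. Therefore $\widehat F(\xi_b)$ vanishes unless $b\in\bar V^\perp$, which means that $\Phi_\xi(y)$ depends only on $y''$.

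On the other hand $LK\tau\ge M^9$. By Poisson summation, $\Psi(\theta)\ll M^{-30}$ whenever $\operatorname{dist}(\theta,m^{-1}\Z)>\tau$. So
\begin{equation}\label{omega}
\Omega(\xi_b)=\sum_{v\in\mathcal Z(\xi)}\omega_v\Psi(v\cdot\xi_b)+O(M^{-20}),
\end{equation}
and the sum on the right depends only on $b'$.

\medskip
Step 3. Evaluating the Gauss sums on $\bar V$, we find
$$
\Big|\sum_{y'\in\bar V}\kappa_r(y'+y'')e_m(-\langle b',y'\rangle)\Big|^2
=m^j\Big|\sideset{}{^*}\sum_{a\bmod m}\Big(\frac am\Big)^je_m\big(a\Delta-\overline{4a}\,Q(b')\big)\Big|^2,
$$
where $\Delta=Q(y''-r'')-\nu(r)$. By the bounds for Gauss, Sali\'e and Kloosterman sums, this is at most $4m^{j+1}$ unless $j$ is even and $\Delta=Q(b')=0$. In that case it is at most $m^{j+2}$. Put
$$
n_V(y)=\#\{r\in\mathcal R:\ Q(y''-r'')=\nu(r)\},\qquad
\varrho=m^{-4}\sum_{b:\ Q(b')=0}\Omega(\xi_b)+M^{-20}.
$$
In $J(\xi)$ we replace $\Omega(\xi_b)$ by its maximum over $b''$, which changes it by $O(M^{-20})$ in view of (\ref{omega}). Parseval's identity in $b''$ then yields
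\begin{equation}\label{J}
J(\xi)\ll m^5\|\Phi_\xi\|_2^2+\varrho\,m^2\sum_yn_V(y)|\Phi_\xi(y)|^2 .
\end{equation}
The second term is absent when $j$ is odd. It vanishes when $j=4$, because $\nu(r)\ne0$. We always have $\varrho\ll1$ and $n_V\le m^4$.

Suppose that $j=2$ and $\det V>M^{1/10}$. The set $\{b:Q(b')=0\}$ is either $\bar V^\perp$ or the union of the spaces $U^\perp$ for the two isotropic lines $U$ of $\bar V$. We apply (\ref{mass}), in which the terms with $v\notin V$ are negligible. A lattice of rank two with covolume $A$ and shortest non-zero vector $v_1$ has $O(1+M/|v_1|+M^2/A)$ points with $|v|\le2M$. For $U=\bar V$, the right side of (\ref{mass}) is therefore $O(M^{-1/20})$. For an isotropic line $U$, the vectors of $V$ which reduce into $U$ form a sublattice of index $m$ on which $m\mid Q(v)$, so that $|v_1|\gg M^{1/2}$. The right side is again $O(M^{-1/20})$. Hence $\varrho\ll M^{-1/20}$ in this case.

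There remain the zero lattice and the primitive lattices of rank two with $\det V\le M^{1/10}$. By counting Pl\"ucker coordinates, their number is $O(M^{3/10})$. For each of them $\sum_yn_V(y)\le2m^3|\mathcal R|$. Let $\mathcal Y$ be the set of those $y\in\F_m^4$ for which $n_V(y)>m^{7/2}$ for at least one of these lattices. This set does not depend on $\xi$, and $|\mathcal Y|\ll M^{-1/5}|\mathcal R|$. In all cases, (\ref{J}) gives
$$
J(\xi)\ll m^6\Big(M^{-1/20}\|\Phi_\xi\|_2^2+\sum_{y\in\mathcal Y}|\Phi_\xi(y)|^2\Big).
$$
We integrate over $\xi$ and add the contribution of $f_m$. This gives
$$
\mathcal E(f)\ll m^6\Big(M^{-1/20}\|f\|_2^2+\|f_m\|_2^2+\sum_{y\bmod m\,\in\,\mathcal Y}|f(y)|^2\Big).
$$
A residue class modulo $m$ contains at most $(D/m)^4$ points of $\mathcal C$, so the lemma follows from (\ref{energy}).
\end{proof}

Putting the two cases together, we arrive at the estimate which is needed in \S\ref{s4}.

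\begin{prop}\label{key}
With $w$ as in (\ref{weight}),
$$
\sum_{x\in X}\Big|\sum_yf(y)\,w\big(Q(x-y)-\lambda(x)\big)\Big|\ll D^2L^{-1/3}\big(\|f\|_2|X|^{1/2}+\|f\|_\infty|X|\big).
$$
\end{prop}

\begin{proof}
For a suitable choice of $g$, the left side is $\ll D^{-1}\E_{\ell,m,k}|B_q(X)|$. For each $m$ we split $X$ into three parts. Let $X_0$ be the set of $x$ with $m\mid\lambda(x)$. Among the remaining $m$-classes, let $X_1$ be the union of the small ones and $X_2$ the union of the large ones.

Since $1\le\lambda(x)\le D^2$, each $x$ lies in $X_0$ for $O(1)$ primes $m$. So $\E_m|X_0|\ll|X|(\log M)/M$, and (\ref{trivial}) is sufficient for $X_0$. Lemma \ref{small} is sufficient for $X_1$.

A residue class modulo $m$ contains at most $\delta^{-1}$ large classes, and the total number of large classes is at most $\delta^{-1}(D/m)^{-4}|X|$. Hence $X_2$ is a disjoint union of at most $\delta^{-1}$ sets $X'$ to which Lemma \ref{large} applies, with $|\mathcal R|(D/m)^4\le\delta^{-1}|X|$. Using Lemma \ref{good} for the average of $\|f_m\|_2$, we obtain
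$$
\E_{\ell,m,k}|B_q(X_2)|\ll\delta^{-1}D^3(\log D)\Big(M^{-1/40}\|f\|_2|X|^{1/2}+\delta^{-1/2}M^{-1/10}\|f\|_\infty|X|\Big).
$$
This is sufficient too, since $\delta^{-1}M^{-1/40}=L^{-8}$ and $\delta^{-3/2}M^{-1/10}=L^{-262}$.
\end{proof}

\section{Maximal inequality and pointwise convergence}\label{s4}

We return to the notation of \S\ref{s2}. For $N\ge N_0$ we use the results of \S\ref{s3} with
$$
L=R^{30},\qquad D=RN .
$$
Then $M=N^{0.012}$, and $K=D/(LM)$ lies in the permitted range. Following Jutila \cite{Ju}, we approximate the constant function $1$ on $\T$ by
$$
W(t)=\frac{N^2}Z\sum_q\ \sideset{}{^*}\sum_{a\bmod q}\mathbf 1_{[0,N^{-2}]}(t-a/q),
$$
where $q$ runs over the moduli of \S\ref{s3}. Its Fourier coefficients are
\begin{equation}\label{What}
\int_0^1W(t)e(nt)\,dt=w(n)\int_0^1e(\beta n/N^2)\,d\beta .
\end{equation}
We have $w(0)=1$. The weight $w(n)$ is the product of $\sum_\ell c_\ell(n)/\sum_\ell(\ell-1)$ and the two similar factors for $m$ and $k$. For $n\ne0$ the first factor is $O(L^{-1}\log L\,\log(2|n|))$, and likewise for the others. By Parseval's identity,
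\begin{equation}\label{jutila}
\int_0^1|1-W(t)|^2dt\ll N^\epsilon R^{-2}.
\end{equation}

For every $t$ choose a representation $t=a/s+\beta$ with $(a,s)=1$, $s\le N$ and $|\beta|\le1/(sN)$, and let $\rho=s/N+sN|\beta|$ as in \S\ref{s2}. For $H=1,2,4,\dots,2N$, let $\mathcal T_H$ be the set of $t$ with $1/H<\rho\le2/H$. These sets cover $\T$. On $\mathcal T_H$ we have, by (\ref{poisson})--(\ref{gsum}),
\begin{equation}\label{TH}
s\le\frac{2N}H,\qquad\|st\|\le\frac2{NH},\qquad\Theta(t,\xi)\ll N^2H^2\exp(-cH^2\|s\xi\|^2).
\end{equation}
In particular $\mathcal T_H$ has measure $O(H^{-2})$. Together with (\ref{circle}) and Lemma \ref{sing}, this gives for every $N$ the bound
\begin{equation}\label{onescale}
\Big\|\max_{\lambda\in\Lambda(N)}|A_\lambda f|\Big\|_2\ll N^\epsilon\|f\|_2 .
\end{equation}

\begin{lem}\label{rest}
Let $N\ge N_0$, $f\in\ell^2(\Z^4)$ and $F=f-\Pi_Nf$. Then
$$
\int_0^1|1-W(t)|\,\|U_tF\|_2\,dt\ll N^{2+\epsilon}R^{-1/2}\|f\|_2 .
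$$
\end{lem}

\begin{proof}
Suppose that $t\in\mathcal T_H$ and $W(t)\ne0$, so that $|t-a'/q|\le N^{-2}$ for some reduced fraction $a'/q$ with $D<q\le8D$. Then $1/(8RN)\le\|sa'/q\|\le4/(NH)$, and hence $H\le32R$. In view of (\ref{jutila}), we have for all $H$
\begin{equation}\label{first}
\int_{\mathcal T_H}|1-W(t)|^2dt\ll N^\epsilon(R+H)^{-2}.
\end{equation}

Let $\xi$ be a frequency at which the multiplier of $\Pi_N$ is not $1$. Then $\|s_0\xi\|>s_0R/N$ for all $1\le s_0\le R$. Put $Y=2N/H$ and $\eta=(\log N)/H$, and let $\mathcal N$ be the number of positive integers $s\le Y$ with $\|s\xi\|\le\eta$. We bound $\mathcal N$ by a familiar argument of Vinogradov. If $\mathcal N\ge Y/R$, then among these integers and $0$ there are two which differ by some $s_0\le R$. The number $\vartheta=\|s_0\xi\|$ satisfies $s_0R/N<\vartheta\le2\eta$. Along a progression with difference $s_0$, one coordinate of $s\xi$ moves in steps of length $\vartheta$. So each of the $s_0$ progressions contributes $O((Y\vartheta/s_0+1)\eta/\vartheta)$ to $\mathcal N$. In all cases
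$$
\mathcal N\ll Y/R+\eta Y+\eta N/R\ll Y(\log N)(H^{-1}+R^{-1}).
$$
Each $s$ accounts for a subset of $\mathcal T_H$ of measure at most $4/(NH)$, and the $s$ with $\|s\xi\|>\eta$ are negligible by (\ref{TH}). By Plancherel's theorem,
\begin{equation}\label{second}
\int_{\mathcal T_H}\|U_tF\|_2^2\,dt\ll N^4H^2(\log N)(H^{-1}+R^{-1})\|f\|_2^2 .
\end{equation}
The product of the bounds (\ref{first}) and (\ref{second}) is $O(N^{4+2\epsilon}R^{-1}\|f\|_2^2)$. Now apply Cauchy's inequality and sum over $H$.
\end{proof}

We can now show that the error term decays on bounded functions.

\begin{prop}\label{error}
Let $N\ge N_0$ and $\alpha\ge1/R$. If $f\in\ell^2(\Z^4)$ and $|f|\le1$, then
$$
\#\Big\{x\in\Z^4:\ \max_{\lambda\in\Lambda(N)}|A_\lambda f(x)-M_\lambda f(x)|>\alpha\Big\}\ll R^{-1/2}\alpha^{-2}\|f\|_2^2 .
$$
\end{prop}

\begin{proof}
Put $F=f-\Pi_Nf$, so that $\|F\|_2\le\|f\|_2$ and $\|F\|_\infty\ll R^5$. By Lemma \ref{low}, it is enough to count the points at which $|A_\lambda F|>\alpha/2$ for some $\lambda\in\Lambda(N)$. By (\ref{circle}) and Lemma \ref{sing},
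$$
|A_\lambda F|\ll N^{-2+\epsilon}\int_0^1|1-W(t)|\,|U_tF|\,dt+N^{-2+\epsilon}|P_\lambda F|,\qquad
P_\lambda=\int_0^1W(t)e(-\lambda t)U_t\,dt .
$$
The first term is handled by Lemma \ref{rest} and Chebyshev's inequality. For the second, let $X$ be a finite set such that for every $x\in X$ there is $\lambda(x)\in\Lambda(N)$ with $|P_{\lambda(x)}F(x)|\gg\alpha N^{2-\epsilon}$. By (\ref{What}),
$$
P_\lambda F(x)=\int_0^1e(-\beta\lambda/N^2)\sum_yF(y)\,e^{-\pi(1-2i\beta)Q(x-y)/N^2}\,w\big(Q(x-y)-\lambda\big)\,d\beta .
$$
Tile $\R^4$ by cubes of side $D/4$. For $x$ in one of them, we restrict $y$ to the concentric cube of side $D/2$. Since $|w|\le1$, the resulting error is $O(N^4R^5e^{-cR^2})=O(1)$. By Fourier inversion, the Gaussian factor is an integral of the characters $e(\theta\cdot(x-y))$ against a measure of bounded total variation. We apply Proposition \ref{key} to $F(y)e(-\theta\cdot y)$ on each of the larger cubes. These cubes have bounded overlap, so summing over them and using Cauchy's inequality gives
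$$
\alpha|X|\ll N^{\epsilon}R^2L^{-1/3}\big(\|F\|_2|X|^{1/2}+R^5|X|\big)
\le N^\epsilon R^{-8}\|f\|_2|X|^{1/2}+N^\epsilon R^{-3}|X| .
$$
As $\alpha\ge1/R$, the last term can be absorbed into the left side when $\epsilon$ is small and $N_0$ is large. Hence $|X|\ll R^{-15}\alpha^{-2}\|f\|_2^2$.
\end{proof}

\begin{thm}\label{max}
Let $Q$ be a positive definite integral quadratic form in four variables, and let $p>2$. Then for all $f\in\ell^p(\Z^4)$,
$$
\Big\|\sup_{\lambda\in\Lambda}|A_\lambda f|\Big\|_p\ll\|f\|_p .
$$
\end{thm}

\begin{proof}
Let $f$ be the indicator function of a finite set $E$, and let $0<\alpha<1$. We count the points at which $A_\lambda f>\alpha$ for some $\lambda\in\Lambda$. By (\ref{onescale}), the scales with $N<N_0$ or $R<2/\alpha$ together contribute $O(\alpha^{-2-\epsilon}|E|)$ points. For the other scales we write $A_\lambda=M_\lambda+(A_\lambda-M_\lambda)$. We sum Proposition \ref{mainterm} over $Y=1,2,4,\dots$ and Proposition \ref{error} over $N$, and find that these scales contribute $O(\alpha^{-2}|E|)$ points. So the maximal operator is of restricted weak type $(p,p)$ for every finite $p>2$. The Marcinkiewicz interpolation theorem \cite[Chapter V]{SW} gives the strong type.
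\end{proof}

Let $T$ be a measure preserving action of $\Z^4$ on a probability space $(\mathcal X,\mu)$. Let $\mathcal K_q$ be the $\sigma$-algebra of sets which are invariant under $q\Z^4$, and let $\mathcal K$ be the $\sigma$-algebra generated by all the $\mathcal K_q$. Our main theorem reads as follows.

\begin{thm}\label{main}
Let $Q$ be a positive definite integral quadratic form in four variables, and let $f\in L^p(\mathcal X)$ with $p>2$. Let $\lambda$ tend to infinity in $\Lambda$.

i) If $\E(f\mid\mathcal K)=0$, then $A_\lambda f\to0$ almost everywhere.

ii) If the action is totally ergodic, then $A_\lambda f\to\int f\,d\mu$ almost everywhere.

iii) For any action, almost every $x$ has the following property: $A_{\lambda_i}f(x)$ converges for every sequence $\lambda_i\to\infty$ in $\Lambda$ which converges in $\widehat\Z$.
\end{thm}

\begin{proof}
We may assume $p<\infty$. Every summable kernel on $\Z^4$ acts on functions on $\mathcal X$, and we keep the same names for the resulting operators. By Calder\'on's transference principle \cite{Ca}, Proposition \ref{mainterm}, Theorem \ref{max} and, for $\alpha\ge2/R$, Proposition \ref{error} hold on $\mathcal X$, with $\mu$ in place of the counting measure. Indeed, it is enough to treat finitely many kernels at a time, and these can be approximated in $\ell^1$ by finitely supported ones. One then applies the inequality on $\Z^4$ to the function $z\mapsto f(T^zx)$, cut off to a large cube, and integrates over $x$. This procedure preserves the condition $|f|\le1$.

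i) By the maximal inequality we may assume $|f|\le1$, since $f$ is a limit in $L^p$ of functions $u-\E(u\mid\mathcal K)$ with $u$ bounded. Proposition \ref{error} with $\alpha=R^{-1/8}$ and the Borel--Cantelli lemma show that $A_\lambda f-M_\lambda f\to0$ almost everywhere. By Proposition \ref{mainterm}, the series $\sum_q\sup_\lambda|M_{\lambda,q}f|$ converges almost everywhere. So it suffices to prove that $M_{\lambda,q}f\to0$ almost everywhere for each fixed $q$.

Since $\E(f\mid\mathcal K_q)=0$, the function $f$ lies in the closure in $L^2$ of the span of the functions $u-u\circ T^{qv}$, with $u$ bounded and $v\in\Z^4$. The kernel of $M_{\lambda,q}$ is the product of a bounded $q$-periodic function and of a probability measure smoothed at the scale $N/R$. It therefore differs from its translate by $qv$ by $O_{q,v}(R/N)$ in $\ell^1$ norm. Hence $M_{\lambda,q}(u-u\circ T^{qv})\to0$ uniformly. Proposition \ref{mainterm} extends the almost everywhere convergence to the closure.

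ii) In this case $\mathcal K$ is trivial, and i) applies to $f-\int f\,d\mu$.

iii) By i) we may assume that $f$ is $\mathcal K$-measurable. Then $\E(f\mid\mathcal K_{n!})\to f$ in $L^p$. By the maximal inequality, the functions with the stated property form a closed subspace of $L^p$. So we may assume that $f$ is invariant under some $q\Z^4$, and then that $f\circ T^z=e(-z\cdot\gamma)f$ for some $\gamma\in\Q^4$. Lemmas \ref{kloos} and \ref{sing} give
$$
A_\lambda f=(\mathfrak s_\lambda(\gamma)+o(1))f .
$$
The sum and the local densities in (\ref{ratio}) are uniform limits of periodic functions of $\lambda$, and the local densities are bounded below on $\Lambda$. Hence $\mathfrak s_{\lambda_i}(\gamma)$ converges.
\end{proof}

For spheres in dimension at least five, the next statement is due to Lyall and Magyar \cite{LM}.

\begin{cor}
Let $E\subseteq\Z^4$ have upper Banach density $\delta_0$, and let $0<\epsilon<\delta_0$. There are positive integers $q$ and $\lambda_0$ such that, for every $\lambda_1$, some $x\in E$ satisfies
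$$
\#\{z\in\Z^4:\ Q(z)=\lambda,\ x+qz\in E\}>(\delta_0-\epsilon)\,r(\lambda)
\qquad\text{for all }\lambda\in\Lambda\cap[\lambda_0,\lambda_1].
$$
\end{cor}

\begin{proof}
Let $\mathcal X$ be the closure of the set of translates of $E$ in $\{0,1\}^{\Z^4}$, and let $\mathcal B\subseteq\mathcal X$ consist of the sets which contain $0$. By Furstenberg's correspondence principle \cite{Fu}, there is an invariant probability measure with $\mu(\mathcal B)=\delta_0$. Put $f=\mathbf 1_{\mathcal B}$ and $f^{(q)}=\E(f\mid\mathcal K_q)$, and form the averages for the action $z\mapsto T^{qz}$. This action has the same $\sigma$-algebra $\mathcal K$. So Theorem \ref{main} i) gives
$$
\limsup_\lambda|A_\lambda f-f^{(q)}|\le\sup_\lambda\big|A_\lambda\big(\E(f\mid\mathcal K)-f^{(q)}\big)\big|
$$
almost everywhere. The constant in the maximal inequality on $L^3$ does not depend on the action. Hence, for $q=n!$ with $n$ large, the right side is less than $\epsilon/2$ outside a set of measure less than $\epsilon/2$. On the other hand
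$$
\mu\big(\mathcal B\cap\{f^{(q)}>\delta_0-\epsilon/2\}\big)=\int_{f^{(q)}>\delta_0-\epsilon/2}f^{(q)}\,d\mu\ge\epsilon/2 .
$$
Thus $\liminf A_\lambda f>\delta_0-\epsilon$ at some point of $\mathcal B$. On every finite subset of $\Z^4$, this point agrees with a translate of $E$.
\end{proof}

\begin{rem}
The restriction on $\lambda$ cannot be dropped. If $Q$ is anisotropic at $\p$, then $r(\p^{2i}\lambda)$ stays bounded as $i\to\infty$, and even mean convergence fails for a Bernoulli action. For the sum of four squares and $e_0=1$, the set $\Lambda$ consists of all positive integers which are not divisible by $4$, and Theorem \ref{max} is the inequality conjectured in \cite{Hu12} and \cite{Hu19}. It fails for $p=2$, because the maximal function of a point mass has squared norm $\sum_{\lambda\in\Lambda}1/r(\lambda)$, and $r(\lambda)=8(\lambda+1)$ for every odd prime $\lambda$. Pointwise convergence for $p=2$ is not treated in this paper.
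\end{rem}

\end{document}
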